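# Homogenization of waves in random media up to the Rayleigh time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wave equation $\partial_t^2u=\nabla\cdot a(x/\varepsilon)\nabla u$ in dimension $d\ge2$, for random coefficients with short-range dependence and arbitrary contrast. Long-time homogenization was known for times up to about $\varepsilon^{-d/2}$. We prove it for all $t\ll\varepsilon^{-d}$. At times of order $\varepsilon^{-d}$ we show that the mean wave is damped at an explicit rate obeying Rayleigh's law, and we compute the limiting variance. For random checkerboards and Poisson inclusions the rate is positive, so $\varepsilon^{-d}$ is the exact time horizon of homogenization.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$, and let $\omega=(\omega_y)_{y\in\mathbb Z^d}$ be i.i.d., with shifts $\tau_y$. Throughout, $a(x,\omega)$ is a measurable field of real symmetric matrices such that

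- $\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}$ for some $\Lambda<\infty$;
- $a(x+y,\omega)=a(x,\tau_y\omega)$ for $y\in\mathbb Z^d$;
- $a(x,\omega)$ depends only on the $\omega_y$ with $|x-y|<r_0$, for some $r_0>\sqrt d$.

This covers checkerboards, Poisson inclusions, and functions of white noise convolved with a compactly supported kernel. Set $L_\varepsilon=-\nabla\cdot a(\cdot/\varepsilon)\nabla$ and
$$u_\varepsilon(t)=\cos(t\sqrt{L_\varepsilon})\,u_0 .$$
Let $\bar a\ge\mathrm{Id}$ be the homogenized matrix and $q(\xi)=\xi\cdot\bar a\xi$.

We write $Q=[0,1)^d$, $\mathbb T=[-\pi,\pi)^d$, $D=-\mathrm i\nabla$, $d^*\xi=(2\pi)^{-d}d\xi$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $[Z]_p=(\mathbb E|Z|^p)^{1/p}$. Unmarked norms are $L^2$ or operator norms. We put $\ell(r)=\log(2+r)$ if $d=2$ and $\ell(r)=1$ if $d\ge3$. Implicit constants depend on the law of $a$ and on the exponents displayed. In decay bounds $\langle\cdot\rangle^{-p}$, the exponent $p$ is arbitrarily large.

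### 1.2 Previous results

Benoit and Gloria [BG] approximated $u_\varepsilon$ by the solution of a higher-order homogenized equation. Their root-mean-square error contains the term $\varepsilon^nt\,\mu(t/\varepsilon)$, where $n$ is the number of available correctors and $\mu$ is the growth of the last one. For generic short-range media this requires at least $t\ll\varepsilon^{-d/2}$.

To my knowledge, the best later results are the following.

- Duerinckx, Gloria and Ruf [DGR] treat Gaussian fields. For integrable covariance they prove homogenization for $t\ll\varepsilon^{-d/2}|\log\varepsilon|^{-1/2}$ if $d$ is even, and for $t\ll\varepsilon^{-(d-1)/2}$ if $d\ge3$ is odd. They note that the two-scale expansion cannot be pushed further, but that ballistic transport could last longer.
- Duerinckx and Gloria [DG] derive dispersive estimates from homogenization up to $t=\varepsilon^{-d/2+\delta}$, for all $d$ and all $\delta>0$.
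- For $d=1$, Schäffner and Schweizer [SS] found the critical time $\varepsilon^{-1}$ for i.i.d. media with matched impedance.

Physics predicts an attenuation rate of order $|k|^{d+1}$ at wave number $k$ (Rayleigh's law, see e.g. [GS]). This corresponds to $t\sim\varepsilon^{-d}$. Rigorous results at the scattering time, such as [LS] for lattice waves and [BDH] for the Anderson model, assume weak disorder.

### 1.3 New results

**Theorem 1.** *There are real polynomials*
$$p_\varepsilon(\xi)=q(\xi)+\sum_{4\le n\le d+2,\ n\text{ even}}\varepsilon^{n-2}P_n(\xi),$$
*with $P_n$ homogeneous of degree $n$, such that $\bar u_\varepsilon(t)=\cos(t|p_\varepsilon(D)|^{1/2})u_0$ satisfies, for all $0<\varepsilon\le1$ and $t\ge0$,*
$$\mathbb E\|u_\varepsilon(t)-\bar u_\varepsilon(t)\|^2\le C\big(\varepsilon^2\ell(1/\varepsilon)+\varepsilon^dt\big)\|u_0\|^2_{H^{d/2+1}} .$$
*For $n<d+2$, $P_n$ does not depend on $\varepsilon$. For even $d$, $P_{d+2}$ may depend on $\varepsilon$, with coefficients $O(\log(2/\varepsilon))$.*

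For small $\varepsilon$ we have $p_\varepsilon\ge0$ on $|\xi|\le\varepsilon^{-1/2}$, and discarding the higher frequencies costs $O(\varepsilon)$. So, up to a frequency filter as in [BG], $\bar u_\varepsilon$ solves the homogenized equation $\partial_t^2\bar u+p_\varepsilon(D)\bar u=0$. In dimension $3$, for example, a fourth-order equation is valid for all $t\ll\varepsilon^{-3}$.

The description of the critical time needs two definitions.

*The frequency distribution of a plane wave.* Let $\mathcal H_k$ be the Hilbert space of random fields with $u(x+y,\omega)=e^{\mathrm ik\cdot y}u(x,\tau_y\omega)$ for $y\in\mathbb Z^d$, with squared norm $\mathbb E\int_Q|u|^2$. The form $\mathbb E\int_Q\overline{\nabla u}\cdot a\nabla u$ defines a self-adjoint operator $\mathcal L_k\ge0$ on $\mathcal H_k$. Let $\mu_k$ be the spectral measure of $\sqrt{\mathcal L_k}$ for the unit vector $e^{\mathrm ik\cdot x}$, and let $m(k)$ be its smallest median.

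*The damping rate.* Let $\omega'$ be an independent copy of $\omega$. For a function $Z$ of $\omega$, let $Z^y$ be its value when $\omega_y$ is replaced by $\omega'_y$, and put $\Delta_yZ=Z^y-Z$. Let $\mathcal F_y$ be generated by the $\omega_{y'}$ with $y'\le y$ in lexicographic order. Let $\Phi$ be the matrix with columns $\mathsf e_\alpha+\nabla\phi_\alpha$, where the $\phi_\alpha$ are the first-order correctors. Define
$$T_y=\int_{\mathbb R^d}(\Phi^y)^{\mathsf T}(a^y-a)\Phi\,dx,\qquad M=\mathbb E[T_0\mid\mathcal F_0],$$
$$\gamma(\xi)=\frac{\pi}{2\sqrt{q(\xi)}}\int_{\mathbb R^d}\mathbb E\big[(\zeta\cdot M\xi)^2\big]\,\delta\big(q(\zeta)-q(\xi)\big)\,d^*\zeta .$$
The function $\gamma\ge0$ is homogeneous of degree $d+1$.

**Theorem 2 (Rayleigh's law).**

*(a) Let $k\to0$ with $k/|k|\to\mathsf n$. The image of $\mu_k$ under $s\mapsto(s-m(k))/|k|^{d+1}$ converges weakly to the Cauchy law with characteristic function $e^{-\gamma(\mathsf n)|\tau|}$.*

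*(b) Let $u_0\in L^2$ and $T<\infty$. As $\varepsilon\to0$, uniformly in $0\le t\le T\varepsilon^{-d}$,*
$$\big\|\mathbb Eu_\varepsilon(t)-e^{-\varepsilon^dt\gamma(D)}\cos\big(t\,m(\varepsilon D)/\varepsilon\big)u_0\big\|\to0,$$
$$\mathbb E\|u_\varepsilon(t)-\mathbb Eu_\varepsilon(t)\|^2-\frac12\int\big(1-e^{-2\varepsilon^dt\gamma(\xi)}\big)|\hat u_0(\xi)|^2d^*\xi\to0 .$$

*(c) We have $\gamma(\xi)>0$ for all $\xi\ne0$ in the following two models:*

- *the checkerboard, where $a=\omega_y\mathrm{Id}$ on $y+Q$ and $\omega_0$ is not a.s. constant;*
- *Poisson inclusions, where $a=\alpha_1\mathrm{Id}$ on a union of equal balls centred at the points of a Poisson process, $a=\alpha_2\mathrm{Id}$ elsewhere, and $\alpha_1\neq\alpha_2$. We choose the unit of length so that the radius exceeds $\sqrt d$.*

**Corollary 3 (exact horizon).** *Suppose $\gamma>0$ off the origin and $0\ne u_0\in H^{d/2+1}$. There exist deterministic functions $w_\varepsilon$ with $\sup_{t\le T_\varepsilon}\mathbb E\|u_\varepsilon(t)-w_\varepsilon(t)\|^2\to0$ if and only if $\varepsilon^dT_\varepsilon\to0$.*

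**Corollary 4 (ballistic transport).** *Let $0\neq u_0\in H^{d/2+1}$. There are $c,t_0>0$ such that, for small $\varepsilon$ and $t_0\le t\le c\varepsilon^{-d}$,*
$$\mathbb E\int_{|x|\ge t/2}|u_\varepsilon(t)|^2\ge\tfrac14\|u_0\|^2 .$$

In the terminology of [BG], Corollary 4 is asymptotic ballistic transport of order $d-1$, for every $d\ge2$. The order obtained there is at most $\lfloor d/2\rfloor-1$, for $d\ge3$.

We do not treat $d=1$, systems, or long-range correlations, and we do not address the higher-order energy-norm expansions of [DGR].

### 1.4 Method

We replace higher-order correctors by an exact reduction. Adding a low-pass filter to $L_\varepsilon$ makes it coercive. The Birman–Schwinger identity then expresses the low-energy resolvent through a random matrix on $\mathbb Z^d$ whose entries fluctuate by $O(\varepsilon^{d/2})$, whatever the contrast of $a$.

We study this weakly disordered matrix by a self-consistent equation, the Ward identity and a bootstrap in the spectral parameter. These are standard devices of random matrix theory [EY]. The idea of controlling resolvent fluctuations through $\ell^4$ norms and restriction-type estimates is taken from Black, Drogin and Hernández [BDH]. The resampling estimates follow Gloria and Otto [GO1]. The existence of twice as many effective coefficients as correctors parallels Duerinckx's elliptic result [D], which we do not use.

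## 2. Standard tools

**Correctors** ([AKM, Chapters 4 and 6], [GO2]). The field $\Phi$ is stationary, $\mathbb E\int_Q\Phi=\mathrm{Id}$, and $\nabla\cdot a\Phi\mathsf e_\alpha=0$. There are skew-symmetric $\sigma_\alpha$ with $\nabla\cdot\sigma_\alpha=(a\Phi-\bar a)\mathsf e_\alpha$. The $\phi_\alpha$ are a.s. sublinear, and
$$\mathbb E\int_{x+Q}|\phi|^2+|\sigma|^2\lesssim\ell(|x|).\tag{1}$$

**Large-scale Lipschitz estimate** ([AKM, Theorem 3.3]). There is a stationary field $X_y\ge1$, with all moments finite, such that every $a$-harmonic $h$ in a ball $B(y,R)$ with $y\in\mathbb Z^d$ and $R\ge r_0$ satisfies
$$\int_{B(y,r_0)}|\nabla h|^2\le X_y^2\,R^{-d}\int_{B(y,R)}|\nabla h|^2.\tag{2}$$
Put $Y_y=X_y\,(X_y)^y$, which also has all moments. Taking $h=x_\alpha+\phi_\alpha$ and $R\to\infty$ gives $|T_y|\lesssim Y_y$.

**Resampling.** For bounded $Z,\tilde Z$ and $p\ge2$,
$$[Z-\mathbb EZ]_p\lesssim\Big[\Big(\sum_y|\Delta_yZ|^2\Big)^{1/2}\Big]_p,\tag{3}$$
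$$\mathbb E[Z\tilde Z]-\mathbb EZ\,\mathbb E\tilde Z=\sum_y\mathbb E\big[\mathbb E[\Delta_yZ\mid\mathcal F_y]\,\Delta_y\tilde Z\big].\tag{4}$$
Inequality (3) follows from [BBLM, Theorem 2]. For (4), use the Hoeffding decomposition $Z=\sum_IZ_I$ over finite sets $I\subset\mathbb Z^d$. Then $\mathbb E[\Delta_yZ|\mathcal F_y]=-\sum_{\max I=y}Z_I$, which is orthogonal to $\tilde Z^y$. So the $y$-th term of (4) is $\sum_{\max I=y}\mathbb E[Z_I\tilde Z_I]$.

**Bloch transform.** The map $u\mapsto\sum_ye^{\mathrm ik\cdot y}u(x-y,\tau_y\omega)$ is unitary from $L^2(dx\otimes\mathbb P)$ to $\int_{\mathbb T}^\oplus\mathcal H_k\,d^*k$, and commutes with $\nabla$ and with $a$. It sends a deterministic $u$ with Fourier support in $\mathbb T$ to $\hat u(k)e^{\mathrm ik\cdot x}$. Hence, for deterministic $u,v$ with Fourier support in $\varepsilon^{-1}\mathbb T$ and bounded Borel $f$,
$$\mathbb E\langle v,f(\sqrt{L_\varepsilon})u\rangle=\int\overline{\hat v(\xi)}\,\hat u(\xi)\int f(s/\varepsilon)\,\mu_{\varepsilon\xi}(ds)\,d^*\xi.\tag{5}$$
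After conjugation by $e^{\mathrm ik\cdot x}$, the forms of $\mathcal L_k$ have a fixed domain and are polynomial in $k$. So $k\mapsto\mu_k$ is weakly continuous.

**Stein–Tomas inequality** ([St, Chapter IX]). On a smooth compact hypersurface with nonvanishing Gauss curvature, $\|\hat f\|_{L^2(dS)}\lesssim\|f\|_{L^r}$, where $r=\frac{2(d+1)}{d+3}\ge\frac65$. The constant is uniform under small smooth perturbations of the hypersurface.

## 3. Reduction to a weakly disordered matrix

From now on $N$ is a sufficiently large power of two, say $N\ge N_0$, and
$$\theta=N^{-d},\qquad L=L_{1/N},\qquad x_y=y/N,\qquad B_y=B(x_y,r_0/N).$$
Resampling $\omega_y$ changes the coefficients of $L$ only in $B_y$.

Fix an even $\chi\in C_c^\infty(\{|\xi|<3\};[0,1])$ equal to $1$ on $|\xi|\le2$. Let $\hat\rho=\chi$, and $\rho_j=\rho(\cdot-j)$ for $j\in\mathbb Z^d$. Define $S:L^2(\mathbb R^d)\to\ell^2(\mathbb Z^d)$ by $(Su)_j=\int\rho_ju$. Since $\chi$ is supported in $\mathbb T$, we have $S^*S=\chi(D)^2$ and $\|S\|\le1$. We use the three operators
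$$A(z)=L+S^*S-z\quad(|z|\le\tfrac34),\qquad A'(z)=L+\tfrac14\chi(2D)^2-z\quad(|z|\le\tfrac3{16}),\qquad L+1.$$
Each has the form $\mathsf A=L+V(D)$, where $V$ is a constant plus a $C_c^\infty$ function and $|\xi|^2+\operatorname{Re}V(\xi)\ge c\langle\xi\rangle^2$.

**Lemma 5.** *The following hold uniformly in $N$ and $z$, for each $p\in\mathbb R$.*

*(a) The equation $\mathsf Au=f+\nabla\cdot h$ has a unique solution with $\langle x\rangle^pu\in H^1$ whenever the right side below is finite, and*
$$\|\langle x\rangle^pu\|_{H^1}\lesssim\|\langle x\rangle^pf\|+\|\langle x\rangle^ph\|.$$

*(b) Let $\bar u$ be deterministic with $|\bar u|+|\nabla\bar u|+|\nabla^2\bar u|\lesssim\langle x\rangle^{-p-d}$, and let $\mathsf Au=(q+V)(D)\bar u$. Then*
$$\mathbb E\int\langle x\rangle^{2p}\big(|u-\bar u|^2+|\nabla u-\Phi(Nx)\nabla\bar u|^2\big)\lesssim N^{-2}\ell(N).$$

*(c) The functions $v_j=\mathsf A^{-1}\rho_j$ satisfy $\|\nabla v_j\|_{L^2(B_y)}\lesssim\theta^{1/2}X_y\langle x_y-j\rangle^{-p}$.*

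*Proof.* (a) The operator $\mathsf A$ is coercive on $H^1$. The weight $\varpi=\langle\delta x\rangle^p$ satisfies $|\nabla\log\varpi|\lesssim\delta$ and $|\varpi(x)/\varpi(x')-1|\lesssim\delta\langle x-x'\rangle^{|p|+1}$. So $\varpi\mathsf A\varpi^{-1}-\mathsf A$ has norm $O(\delta)$ from $H^1$ to $H^{-1}$. Take $\delta$ small and apply Lax–Milgram.

(b) By the corrector equations, the remainder $r=u-\bar u-N^{-1}\phi_\alpha(N\cdot)\partial_\alpha\bar u$ solves
$$\mathsf Ar=N^{-1}\nabla\cdot\big((a\phi_\alpha-\sigma_\alpha)(N\cdot)\nabla\partial_\alpha\bar u\big)-N^{-1}V(D)\big(\phi_\alpha(N\cdot)\partial_\alpha\bar u\big).$$
Apply (a) and (1).

(c) By (a), $\|\langle x-j\rangle^pv_j\|_{H^1}\lesssim1$. Hence $|Lv_j|\lesssim|v_j|+\langle x-j\rangle^{-p}$. Kato's inequality $L|v_j|\le|Lv_j|$ and the local bound for subsolutions [GT, Theorem 8.17] give $|v_j|+|Lv_j|\lesssim\langle x-j\rangle^{-p}$.

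Let $R_n=2^nr_0/N$ for $0\le n\le n_*=\log_2N$. Let $h_n$ be $L$-harmonic in $B(x_y,R_n)$ with boundary values $v_j$. The energy estimate gives
$$R_n^{-d/2}\|\nabla(v_j-h_n)\|_{L^2(B(x_y,R_n))}\lesssim R_n\langle x_y-j\rangle^{-p}.$$
On $B_y$ write $v_j=(v_j-h_0)+\sum_{n<n_*}(h_n-h_{n+1})+h_{n_*}$. Apply (2), rescaled, to each harmonic term, and use $\sum_nR_n\lesssim1$. ∎

Define $K=K(z)=SA(z)^{-1}S^*$, and from now on let $v_j=A(z)^{-1}\rho_j$. Then $K_{ij}=K_{ji}=\int\rho_iv_j$ and $|K_{ij}|\lesssim\langle i-j\rangle^{-p}$. Testing the equations for $v_i^y$ and $v_j$ against each other gives
$$\Delta_yK_{ij}=-\int_{B_y}\nabla v_i^y\cdot(a^y-a)(Nx)\nabla v_j.\tag{6}$$
Lemma 5(c) and (3) then yield
$$|\Delta_yK_{ij}|\lesssim\theta Y_y\langle i-x_y\rangle^{-p}\langle j-x_y\rangle^{-p},\qquad[K_{ij}-\mathbb EK_{ij}]_2\lesssim\theta^{1/2}\langle i-j\rangle^{-p}.\tag{7}$$
The same bounds hold for $K'=SA'(z)^{-1}S^*$.

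Let $J=[\frac1{64},\frac14]$ and
$$\mathcal Z=\{z=E+\mathrm i\eta:\ E\in J,\ \theta\le\eta\le\tfrac14\}.$$
For $z\in\mathcal Z$ put $R=(L-z)^{-1}$ and $G=1+SRS^*$. Then $G_{ij}=G_{ji}$ and $\|G\|\le2/\eta$. The resolvent identity gives $G-1=KG=GK$, so
$$G=(1-K)^{-1},\qquad\Delta_yG=G^y(\Delta_yK)G=G(\Delta_yK)G^y.\tag{8}$$
We also have the Ward identity
$$\operatorname{Im}G=\eta SRR^*S^*=\eta SR^*RS^*\ge\eta(G-1)^*(G-1).\tag{9}$$

The Combes–Thomas argument gives $\|\langle\eta(x-j)\rangle^pR\rho_j\|\lesssim\eta^{-1}$: test the equation with the weight $\langle\delta\eta(x-j)\rangle^{2p}$, for $\delta$ small, and take real and imaginary parts. Since $\eta\ge\theta$, it follows that
$$|G_{ij}|\lesssim\langle i-j\rangle^{-p}\qquad\text{when }|i-j|>\theta^{-2}.\tag{10}$$

These matrices are stationary, meaning $B_{i+l,j+l}(\omega)=B_{ij}(\tau_{Nl}\omega)$. For a stationary matrix $B$, the mean $\mathbb EB$ is a convolution with *symbol* $\sum_j\mathbb EB_{0j}e^{\mathrm ij\cdot\xi}$, $\xi\in\mathbb T$. Let $\kappa=\kappa_N(\xi,z)$, $\kappa'$ and $g$ be the symbols of $\mathbb EK$, $\mathbb EK'$ and $\mathbb EG$. By (5) and continuity in $\xi$,
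$$g(\xi,z)=1+\chi(\xi)^2\int\frac{\mu_{\xi/N}(ds)}{N^2s^2-z}.\tag{11}$$

## 4. The dispersion relation

Set $F=1-\kappa$. It is holomorphic in $z$, even in $\xi$, and real for real $z$. By Lemma 5(b), as $N\to\infty$,
$$F\to F_\infty=\frac{q-z}{q+\chi^2-z}$$
with all $\xi$-derivatives, uniformly in $|z|\le\frac34$.

On $U=\{q\le\frac13\}$ we have $\chi=1$. By Rouché's theorem and Cauchy's formula,
$$F(\xi,z)=(q_N(\xi)-z)\,b_N(\xi,z)\qquad(\xi\in U,\ |z|\le\tfrac12),\tag{12}$$
where $q_N$ is real and even, and $q_N\to q$ and $b_N\to(q+1-z)^{-1}$ with all derivatives.

Let $\mathcal A=\{\frac1{100}\le q\le\frac3{10}\}$. On $U$ we have $\partial_zF_\infty=-(q+1-z)^{-2}$ and $\xi\cdot\nabla F_\infty=2q(q+1-z)^{-2}$. Moreover $\operatorname{Re}(q+1-z)^{-2}\gtrsim1$ for $E\in J$ and $0\le\eta\le\frac14$. So there is $c_0>0$ such that, for $z\in\mathcal Z$,
$$|F|\simeq|q_N-z|\ \text{ and }\ c_0\eta\le-\operatorname{Im}F\lesssim\eta\ \text{ on }U,\qquad|F|\ge c_0\ \text{ on }\mathbb T\setminus\mathcal A.\tag{13}$$
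The coarea formula gives
$$\int_{\mathbb T}|F|^{-1}\lesssim\log N,\qquad\int_{\mathbb T}|F|^{-2}\lesssim\eta^{-1}.\tag{14}$$

**Lemma 6.** *Let $z\in\mathcal Z$.*

*(a) A convolution whose symbol is bounded by $2/|F|$ has norm $\lesssim\log N$ from $\ell^{6/5}$ to $\ell^6$.*

*(b) Let $h$ be periodic, with $\|h\|_{C^2}\lesssim\theta$ and $|h|\le c_0\eta/2$. Then $I_j=\int_{\mathbb T}e^{\mathrm ij\cdot\xi}(F-h)^{-1}d^*\xi$ satisfies $|I_j|\lesssim\langle j\rangle$. If $N\to\infty$ and $z\to E\in J$, then*
$$I_j\to H_j(E):=\int_{\mathbb T}e^{\mathrm ij\cdot\xi}\Big(1+\frac{\chi^2}{q-E-\mathrm i0}\Big)d^*\xi.$$

*Proof.* (a) By duality and Cauchy–Schwarz it suffices to show $\int|\hat f|^2/|F|\lesssim\log N\,\|f\|_{\ell^{6/5}}^2$. Off $\mathcal A$, use $\|f\|_{\ell^2}\le\|f\|_{\ell^{6/5}}$. On $U$, $\hat f$ is the Fourier transform of $S^*f$, and $\|S^*f\|_{L^r}\lesssim\|f\|_{\ell^{6/5}}$ for $r\ge\frac65$. The level sets $\{q_N=\lambda\}$ that meet $\mathcal A$ are small smooth perturbations of ellipsoids. Apply Stein–Tomas on each of them and integrate against $d\lambda/|\lambda-z|$.

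(b) Put $\tilde F=F-h$. Choose $\varphi\in C_c^\infty(\operatorname{int}U\setminus\{0\})$ equal to $1$ on $\mathcal A$. The part of the integral with factor $1-\varphi$ is bounded and converges, by (13). On an annulus containing $\operatorname{supp}\varphi$ we have $\operatorname{Im}\tilde F<0$ and $\xi\cdot\nabla\operatorname{Re}\tilde F\gtrsim1$. So $\log\tilde F$ is well defined there and bounded in $L^2$, and
$$\int\frac{\varphi e^{\mathrm ij\cdot\xi}}{\tilde F}=-\int\log\tilde F\ \nabla\cdot\Big(\frac{\varphi e^{\mathrm ij\cdot\xi}\,\xi}{\xi\cdot\nabla\tilde F}\Big).$$
This proves the bound. If $z\to E$, the logarithm converges a.e., hence in $L^1$, and the other factor converges uniformly. The same formula for $F_\infty(\cdot,E+\mathrm i\eta')$ has the same limit as $\eta'\downarrow0$. Since $1/F_\infty=1+\chi^2/(q-z)$, we obtain $I_j\to H_j(E)$. ∎

Fix a small $k_0>0$. For $0<|k|\le k_0$, let $N(k)\simeq1/|k|$ be the power of two with $q(N(k)k)\in[\frac1{32},\frac18)$. Define
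$$\lambda_N(k)=N^{-2}q_N(Nk),\qquad s_0(k)=\lambda_{N(k)}(k)^{1/2}\simeq|k|.$$

**Lemma 7.** *There are polynomials $p_\varepsilon$ of the form stated in Theorem 1 such that, for $0<\varepsilon|\xi|\le k_0$,*
$$\big||p_\varepsilon(\xi)|^{1/2}-s_0(\varepsilon\xi)/\varepsilon\big|\lesssim\varepsilon^d\langle\xi\rangle^{d+2}.$$

*Proof.* We first compare the scales $N$ and $2N$. The operator $\mathbb EA^{-1}$ commutes with integer translations. Its compression to functions with Fourier support in $\mathbb T$ is therefore a Fourier multiplier, equal to $\kappa$ where $\chi=1$. The same holds for $A'$. Dilation by $2$ conjugates $4A'(z)$ at scale $N$ to $A(4z)$ at scale $2N$. Hence
$$\kappa'(\xi,z)=4\kappa_{2N}(2\xi,4z)\qquad(|\xi|\le1).$$

Next, $A-A'=S^*\Theta S$, where $\Theta$ is the convolution with symbol $1-\frac14\chi(2\xi)^2$. So $K'=K+K\Theta K'$. Taking expectations gives
$$\kappa'=\kappa+\tfrac34\kappa\kappa'+r\qquad(|\xi|\le1,\ |z|\le\tfrac3{16}),$$
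where $r$ is the symbol of $\mathbb E[(K-\mathbb EK)\Theta(K'-\mathbb EK')]$. It is holomorphic in $z$, and by (7) it is $O(\theta)$ with all its $\xi$-derivatives.

For $\xi\in U/2$, evaluate at $z=\frac14q_{2N}(2\xi)$. There $|z|\le\frac18$ and $\kappa'=4$, so $F=r/4$. By (12), $q_N(\xi)-\frac14q_{2N}(2\xi)$ is $O(\theta)$ with all derivatives. Equivalently,
$$|\partial^\alpha(\lambda_N-\lambda_{2N})|\lesssim N^{|\alpha|-d-2}\qquad\text{on }U/(2N).\tag{15}$$

Let $P_{N,n}$ be the homogeneous part of degree $n$ of the Taylor series of $\lambda_N$ at $0$. It vanishes for odd $n$. Summing (15) over dyadic scales gives three facts, where norms refer to coefficients.

- For $n\le d+1$, $P_{N,n}$ has a limit $P_n$, and $\|P_{N,n}-P_n\|\lesssim N^{n-d-2}$. Since $q_N\to q$, we have $P_0=0$ and $P_2=q$.
- $\|P_{N,d+2}-P_{N',d+2}\|\lesssim|\log(N/N')|$.
- The derivatives of $\lambda_N$ of order $d+3$ are $O(N)$ on $U/N$.

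Let $N_\varepsilon$ be the least power of two that is at least $\max(N_0,1/\varepsilon)$. Set $P_{d+2}=P_{N_\varepsilon,d+2}$ and $p_\varepsilon(\xi)=\varepsilon^{-2}\sum_{n\le d+2}P_n(\varepsilon\xi)$. Taylor's formula at scale $N(\varepsilon\xi)$ gives
$$|p_\varepsilon(\xi)-s_0(\varepsilon\xi)^2/\varepsilon^2|\lesssim\varepsilon^d|\xi|^{d+2}(1+|\log|\xi||).$$
Divide by $s_0(\varepsilon\xi)/\varepsilon\simeq|\xi|$. ∎

## 5. The resolvent down to $\eta\simeq\theta$

For $z\in\mathcal Z$ define
$$\mathcal M(z)=1+\sup_j\langle j\rangle^{-1}[G_{0j}]_4,\qquad W=\sum_y\mathbb E[\Delta_yK\mid\mathcal F_y]\,G^y\,\Delta_yK,\qquad\psi_j=\sum_lG_{jl}e^{\mathrm il\cdot\xi}.$$

**Lemma 8 (self-consistent equation).** *We have*
$$Fg=1+\sum_j\mathbb E[W_{0j}\psi_j],\tag{16}$$
$$[W_{0j}]_3\lesssim\theta\mathcal M\langle j\rangle^{-p},\qquad[\psi_j]_2\le1+(\operatorname{Im}g/\eta)^{1/2}\le2/\eta.\tag{17}$$
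*In particular,*
$$|Fg-1|\lesssim\theta\mathcal M\big(1+(\operatorname{Im}g/\eta)^{1/2}\big)\lesssim\theta\mathcal M/\eta.\tag{18}$$

*Proof.* By (8), $\psi_0=1+\sum_lK_{0l}\psi_l$ and $\Delta_y\psi=G^y(\Delta_yK)\psi$. By stationarity, $\mathbb E\psi_l=ge^{\mathrm il\cdot\xi}$. Applying (4) to each pair $(K_{0l},\psi_l)$ gives (16). All sums converge absolutely by (7) and (10).

Since $G^y$ has the law of $G$, (7) and Hölder's inequality give
$$[W_{0j}]_3\lesssim\theta^2\mathcal M\sum_y\langle x_y\rangle^{-p}\langle j-x_y\rangle^{-p}\sum_{l,n}\frac{\langle l-n\rangle}{\langle l-x_y\rangle^{p}\langle n-x_y\rangle^{p}}\lesssim\theta\mathcal M\langle j\rangle^{-p}.$$
Finally, by stationarity, $\mathbb E|\psi_j-e^{\mathrm ij\cdot\xi}|^2$ is the symbol of $\mathbb E[(G-1)^*(G-1)]$. By (9) and (11) it is at most $\operatorname{Im}g/\eta\le\eta^{-2}$. ∎

Write $Z\prec\Psi$ if $[Z]_p\le C_{p,\delta}N^\delta\Psi$ for all $p<\infty$ and $\delta>0$, uniformly in the matrix indices and in $z$ within the stated range. This relation is stable under products, positive powers, and maxima over polynomially many terms. By (10), a bound $G_{ij}\prec\Psi$ with $\Psi\ge\theta$ implies $\|G\delta_0\|_{\ell^\infty}\prec\Psi$. The same holds for $\mathring G:=G-\mathbb EG$.

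**Lemma 9 (fluctuations).** *If $z\in\mathcal Z$ and $\|G\delta_0\|_{\ell^4}^4\prec\Psi$ with $\Psi\ge1$, then $\mathring G_{ij}\prec(\theta\Psi)^{1/2}$.*

*Proof.* By (8), $\Delta_yG=G\Gamma_yG$ with $\Gamma_y=\Delta_yK+(\Delta_yK)G^y\Delta_yK$. Since $\theta\|G^y\|\le2$, (7) gives
$$|(\Gamma_y)_{ln}|\lesssim\theta Y_y^2\langle l-x_y\rangle^{-p}\langle n-x_y\rangle^{-p}.$$
Young's and Jensen's inequalities then give
$$\sum_y|\Delta_yG_{ij}|^2\lesssim\theta\sum_lZ_l\big(|G_{li}|^4+|G_{lj}|^4\big),\qquad Z_l=\theta\sum_yY_y^4\langle l-x_y\rangle^{-p}.$$
The $Z_l$ have bounded moments of all orders, so $\max_{|l-j|\le\theta^{-2}}Z_l\prec1$. The remaining $l$ are controlled by (10). The right side is therefore $\prec\theta\Psi$, and (3) concludes the proof. ∎

**Proposition 10.** *On $\mathcal Z$ we have $\mathring G_{ij}\prec\theta^{1/16}$. There is a constant $C_*\ge1$ such that $\mathcal M(z)\lesssim1$ whenever $z\in\mathcal Z$ and $\eta\ge C_*\theta$.*

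*Proof.* Put $\eta_1=\theta^{31/32}$. For $z=E+\mathrm i\eta$ and $z'=E+\mathrm i\eta'$ with $\eta\le\eta'$, we use
$$G(z)-G(z')=(z-z')SR(z')R(z)S^*,\qquad\|R(z)\rho_j\|\le\frac{\eta'}{\eta}\Big(\frac{\operatorname{Im}G_{jj}(z')}{\eta'}\Big)^{1/2}.\tag{19}$$
The inequality follows from the spectral theorem and (9), and it also holds for $R(z)^*$.

*Step 1: for $\eta\ge\eta_1$, we have $G_{ij}\prec1$ and $|g|\le2/|F|$.*

The bound $G_{ij}\prec1$ is trivial at height $\frac14$. Suppose it holds at height $\eta'$. Let $\Xi=\theta^{-1/128}$ and $\max(\eta_1,\eta'/\Xi)\le\eta\le\eta'$.

By (19), $G_{ij}(z)\prec\Xi$. By (9), $\|G\delta_0\|_{\ell^2}^2\prec\Xi/\eta$, and so $\|G\delta_0\|_{\ell^4}^4\prec\Xi^3/\eta$. Lemma 9 gives $\mathring G_{ij}\prec(\theta\Xi^3/\eta)^{1/2}\le1$.

For the mean, (18) gives $|Fg-1|\prec\theta\Xi/\eta\le\theta^{3/128}$. Hence $|g|\le2/|F|$ for large $N$, and $|\mathbb EG_{ij}|\lesssim\log N$ by (14). Thus $G_{ij}(z)\prec1$. At most $128$ such steps reach $\eta_1$.

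*Step 2: for $\eta\ge\eta_1$, we have $\mathring G_{ij}\prec\theta^{1/4}$ and $\|G\delta_0\|_{\ell^4}^4\prec\theta^{-1/2}$.*

By Step 1 and Lemma 6(a), $\|\mathbb EG\|_{\ell^{6/5}\to\ell^6}\prec1$. With (14) this gives
$$\|\mathbb EG\delta_0\|_{\ell^4}^4\le\|\mathbb EG\delta_0\|_{\ell^2}\|\mathbb EG\delta_0\|_{\ell^6}^3\prec\theta^{-1/2}.$$
Also $\|\mathring G\delta_0\|_{\ell^2}^2\prec1/\eta_1$ by (9). Suppose $\mathring G_{ij}\prec\Psi$ with $\theta^{1/4}\le\Psi\le1$. Then $\|G\delta_0\|_{\ell^4}^4\prec\theta^{-1/2}+\Psi^2/\eta_1$, and Lemma 9 gives
$$\mathring G_{ij}\prec\theta^{1/4}+\theta^{1/64}\Psi.$$
Sixteen iterations starting from $\Psi=1$ prove both claims.

*Step 3: the range $\theta\le\eta\le\eta_1$.*

Let $z_1=E+\mathrm i\eta_1$, and let $\Pi$ be the indicator of $\{|j|\le\theta^{-2}\}$. At $z_1$, Step 2 gives $\|\Pi\mathring G\Pi\|_{\ell^1\to\ell^\infty}\prec\theta^{1/4}$ and $\|\mathbb EG\|_{\ell^{6/5}\to\ell^6}\prec1$. Both operators have norm $O(1/\theta)$ on $\ell^2$. By Riesz–Thorin,
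$$\|\Pi G(z_1)\Pi\|_{\ell^{4/3}\to\ell^4}\prec\theta^{-3/8}+\theta^{-1/4}\lesssim\theta^{-3/8}.$$
By (9) and the $TT^*$ identity, $\|\Pi SR(z_1)\|_{L^2\to\ell^4}\prec\eta_1^{-1/2}\theta^{-3/16}$. By (19), $\|R(z)\rho_0\|\prec\theta^{-1/32}\eta_1^{-1/2}$. Therefore
$$\|\Pi(G(z)-G(z_1))\delta_0\|_{\ell^4}\le\eta_1\|\Pi SR(z_1)\|_{L^2\to\ell^4}\|R(z)\rho_0\|\prec\theta^{-7/32}.$$
With Step 2 and (10), we get $\|G(z)\delta_0\|_{\ell^4}^4\prec\theta^{-7/8}$. Lemma 9 gives $\mathring G_{ij}\prec\theta^{1/16}$.

*Step 4: the bound on $\mathcal M$.*

We have $\int\operatorname{Im}g\,d^*\xi=\operatorname{Im}\mathbb EG_{00}\le\mathcal M$. By (14) and Cauchy–Schwarz,
$$\int_{\mathbb T}|F|^{-1}\big(1+(\operatorname{Im}g/\eta)^{1/2}\big)\lesssim\mathcal M^{1/2}/\eta.\tag{20}$$
So (18) gives $\int|g-1/F|\lesssim\theta\mathcal M^{3/2}/\eta$. Lemma 6(b) with $h=0$ and the bound on $\mathring G$ now yield
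$$\mathcal M\le C_1+C_2\frac\theta\eta\mathcal M^{3/2}\qquad\text{on }\mathcal Z.$$
We may take $C_1\ge9$, so that $\mathcal M\le C_1$ at $\eta=\frac14$. Choose $C_*\geq 1$ with $C_2(2C_1)^{3/2}<C_1C_*$. For $\eta\ge C_*\theta$, the inequality excludes the value $\mathcal M=2C_1$. Since $\mathcal M$ is continuous in $\eta$, it stays below $2C_1$. ∎

## 6. Proof of Theorem 1

**Proposition 11.** *For $0<|k|\le k_0$ and $r>0$,*
$$\mu_k\{s:|s-s_0(k)|>r\}\lesssim\frac{|k|^{d+1}}r+|k|^2\ell(1/|k|).$$

*Proof.* Let $N=N(k)$ and $\xi=Nk$, and let $\nu$ be the image of $\mu_k$ under $s\mapsto N^2s^2$.

*Energies in $J$.* Take $\eta=C_*\theta$ and $E\in J$. By (13), (18) and Proposition 10,
$$\operatorname{Im}g\lesssim\frac\theta{|F|^2}+\frac\theta{|F|}+\frac{(\theta\operatorname{Im}g)^{1/2}}{|F|}.$$
Since $F$ is bounded, this gives $\operatorname{Im}g\lesssim\theta/|F|^2$. By (11) and (13),
$$\nu([E-\eta,E+\eta])\le2\eta\operatorname{Im}g\lesssim\frac{\theta^2}{(E-q_N(\xi))^2+\theta^2}.$$
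Summing over an $\eta$-spaced set of energies in $J$, we obtain
$$\nu\{\lambda\in J:|\lambda-q_N(\xi)|>r\}\lesssim\theta/r.\tag{21}$$

*Energies outside $J$.* Let $u(x)$ be the field $(N^2\mathcal L_k+1)^{-1}e^{\mathrm ik\cdot}$ evaluated at $Nx$. It solves $(L+1)u=e^{\mathrm i\xi\cdot x}$, and $\langle x\rangle^{-d}u\in H^1$ a.s. by stationarity. Apply Lemma 5(b) with $p=-d$ and $\bar u=e^{\mathrm i\xi\cdot x}/(q(\xi)+1)$:
$$\int\Big|\frac1{\lambda+1}-\frac1{q(\xi)+1}\Big|^2\nu(d\lambda)=\mathbb E\int_Q|u-\bar u|^2\lesssim N^{-2}\ell(N).$$
Since $q(\xi)\in[\frac1{32},\frac18]$, this gives $\nu(\mathbb R\setminus J)\lesssim N^{-2}\ell(N)$.

Finally, $|N^2s^2-q_N(\xi)|\gtrsim N|s-s_0(k)|$ and $\theta/N\simeq|k|^{d+1}$. The claim follows from (21). ∎

Integrating this tail bound gives, for every $\tau\ge0$,
$$\int\min\big(4,\tau^2|s-s_0(k)|^2\big)\,\mu_k(ds)\lesssim\tau|k|^{d+1}+|k|^2\ell(1/|k|).$$
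Take $k=\varepsilon\xi$ and $\tau=t/\varepsilon$. To replace $s_0(\varepsilon\xi)/\varepsilon$ by $|p_\varepsilon(\xi)|^{1/2}$, use Lemma 7 and $|\cos x-\cos x'|^2\le2|x-x'|$. For $0<\varepsilon|\xi|\le k_0$ we obtain
$$\int\big|\cos(ts/\varepsilon)-\cos(t|p_\varepsilon(\xi)|^{1/2})\big|^2\mu_{\varepsilon\xi}(ds)\lesssim\big(\varepsilon^2\ell(1/\varepsilon)+\varepsilon^dt\big)\langle\xi\rangle^{d+2}.$$

If $\hat u_0$ is supported in $\varepsilon|\xi|\le k_0$, expand the square and use (5). This shows that $\mathbb E\|u_\varepsilon(t)-\bar u_\varepsilon(t)\|^2$ is the integral of the left side against $|\hat u_0|^2d^*\xi$. For general $u_0$, the remaining part has norm $\lesssim\varepsilon\|\nabla u_0\|$, and both evolutions are contractions on $L^2$. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

Put $\hat W(\xi)=\sum_j\mathbb EW_{0j}e^{\mathrm ij\cdot\xi}$. For $\eta\ge C_*\theta$, (17) and Proposition 10 give $\|\hat W\|_{C^2}\lesssim\theta$. Enlarge $C_*$ so that also $|\hat W|\le c_0\eta/2$. Then $|F-\hat W|\ge|F|/2$ by (13). Equation (16) becomes
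$$(F-\hat W)g=1+\sum_j\mathbb E\big[(W_{0j}-\mathbb EW_{0j})\psi_j\big].\tag{22}$$

**Lemma 12.** *Let $N\to\infty$ and $z\to E\in J$, with $z\in\mathcal Z$ and $\eta\ge C_*\theta$. There is a deterministic, rapidly decaying sequence $\Sigma_j$ such that*
$$\sum_j[\theta^{-1}W_{0j}-\Sigma_j]_2\to0.\tag{23}$$
*With $\beta=\chi/(q+\chi^2-E)$, its symbol is*
$$\hat\Sigma(\xi)=\beta(\xi)^2\int\Big(1+\frac{\chi(\zeta)^2}{q(\zeta)-E-\mathrm i0}\Big)\beta(\zeta)^2\,\mathbb E\big[(\zeta\cdot M\xi)^2\big]\,d^*\zeta.\tag{24}$$
*If $q(\xi)=E$, then $\operatorname{Im}\hat\Sigma(\xi)=2\sqrt{q(\xi)}\,\gamma(\xi)$.*

*Proof.* It suffices to prove the result along a subsequence of any given sequence. By Proposition 10 we may assume that $[G_{ln}-H_{l-n}]_2\to0$ for all $l,n$, where the $H_j$ are deterministic and $|H_j|\lesssim\langle j\rangle$.

*Step 1: the effect of one cell.* Let $\bar v_j$ have Fourier transform $\beta(\xi)e^{-\mathrm ij\cdot\xi}$. Put
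$$t_y^{ij}=-\theta^{-1}\Delta_yK_{ij},\qquad\bar t_y^{ij}=\nabla\bar v_i(x_y)\cdot T_y\nabla\bar v_j(x_y).$$
Lemma 5(b), the convergence $z\to E$, the smoothness of $\bar v_j$ and the bounded overlap of the balls $B_y$ give
$$\sum_y\mathbb E\int_{B_y}|\nabla v_j(x)-\Phi(Nx)\nabla\bar v_j(x_y)|^2dx\to0.$$
Each term is unchanged if $(v_j,\Phi)$ is replaced by $(v_j^y,\Phi^y)$. So (6) and Cauchy–Schwarz give $\theta\sum_y\mathbb E|t_y^{ij}-\bar t_y^{ij}|\to0$. Both $t_y^{ij}$ and $\bar t_y^{ij}$ are $O(Y_y\langle i-x_y\rangle^{-p}\langle j-x_y\rangle^{-p})$. Interpolation with third moments yields
$$\theta\sum_y\mathbb E|t_y^{ij}-\bar t_y^{ij}|^2\to0.\tag{25}$$

*Step 2: a law of large numbers.* Since $K$ is symmetric,
$$\theta^{-1}W_{0j}=\sum_{l,n}\ \theta\sum_y\mathbb E[t_y^{l0}\mid\mathcal F_y]\,G^y_{ln}\,t_y^{nj}.$$
Fix $j,l,n$. By Hölder's inequality we can replace $G^y_{ln}$ by $H_{l-n}$, and then by (25) we can replace $t$ by $\bar t$. Both errors tend to zero in $L^1(\mathbb P)$.

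The field $\mathbb E[T_y|\mathcal F_y]\otimes T_y$ is stationary and ergodic under joint shifts of $(\omega,\omega')$, with mean $\mathbb E[M\otimes M]$. The sum over $l,n$ is dominated as in Lemma 8. The mean ergodic theorem therefore gives, in $L^1(\mathbb P)$,
$$\theta^{-1}W_{0j}\to\Sigma_j:=\sum_{l,n}H_{l-n}\int\mathbb E\big[(\nabla\bar v_l\cdot M\nabla\bar v_0)(\nabla\bar v_n\cdot M\nabla\bar v_j)\big]dx.\tag{26}$$
The third-moment bound in (17) upgrades this to (23).

*Step 3: identification of $H$.* By (22), (23), (17) and (20),
$$\int_{\mathbb T}|g-(F-\hat W)^{-1}|=o(\theta/\eta)\to0.$$
Lemma 6(b) with $h=\hat W$ shows that $H_j=H_j(E)$.

Poisson summation gives $\sum_je^{\mathrm ij\cdot\zeta}\bar v_j(x)=\beta(\zeta)e^{\mathrm i\zeta\cdot x}$ for $\zeta\in\mathbb T$. Multiply (26) by $e^{\mathrm ij\cdot\xi}$, insert the formula for $H_{l-n}(E)$, and use this identity for the sums over $j$, $l$ and $n$. The remaining integral in $x$ is $\int\nabla\bar v_0\,e^{\mathrm i\xi\cdot x}dx=-\mathrm i\xi\beta(\xi)$. This gives (24).

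The last assertion holds because $\beta$ is real, and $\beta=\chi=1$ on $\{q=E\}$. ∎

**Proof of (a).** Let $N=N(k)$. It suffices to argue along subsequences, so assume $Nk\to\xi$. Fix $w$ with $\operatorname{Im}w\ge C_*$ and take $z=q_N(Nk)+\theta w$. Then $z\to E=q(\xi)$.

By (12), $\theta^{-1}F(Nk,z)\to-w$. By Lemma 12, $\theta^{-1}\hat W(Nk)\to\hat\Sigma(\xi)$, which does not depend on $w$. The last term of (22) is $o(\theta/\eta)\to0$. By (11),
$$\int\frac{\mu_k(ds)}{\theta^{-1}(N^2s^2-q_N(Nk))-w}=\theta(g-1)\to\frac1{-\hat\Sigma(\xi)-w}.$$
The limit is the Stieltjes transform of the Cauchy law with centre $-\operatorname{Re}\hat\Sigma(\xi)$ and half-width $2\sqrt{q(\xi)}\gamma(\xi)$, understood as a Dirac mass if $\gamma(\xi)=0$.

Let $s$ have law $\mu_k$. By analyticity in $w$, every vague limit point of the laws of $\theta^{-1}(N^2s^2-q_N(Nk))$ is this probability measure. So these laws converge weakly to it. In particular $Ns\to\sqrt{q(\xi)}$ in probability. Since
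$$\frac{s-s_0(k)}{|k|^{d+1}}=\frac{N^2s^2-q_N(Nk)}\theta\cdot\frac1{|Nk|^{d+1}\big(Ns+q_N(Nk)^{1/2}\big)},$$
the left side converges in law to a Cauchy variable of half-width $\gamma(\xi)/|\xi|^{d+1}=\gamma(\mathsf n)$. The limit has a unique median, so the medians converge to its centre. Subtracting them proves (a). ∎

**Proof of (b).** By density, assume that $\hat u_0$ has compact support. For fixed $\xi\ne0$ put $\vartheta=t\,m(\varepsilon\xi)/\varepsilon$ and $\tau=\varepsilon^dt$. Characteristic functions converge locally uniformly, so (a) gives, uniformly in $\tau\le T$,
$$\int\cos(nts/\varepsilon)\,\mu_{\varepsilon\xi}(ds)=e^{-n\tau\gamma(\xi)}\cos(n\vartheta)+o(1),\qquad n=1,2.$$

By (5), the Fourier transform of $\mathbb Eu_\varepsilon(t)$ on $\varepsilon^{-1}\mathbb T$ is $\hat u_0$ times the integral with $n=1$. Its part outside $\varepsilon^{-1}\mathbb T$ is $O(\varepsilon)$ in $L^2$, because $\|\nabla u_\varepsilon(t)\|\lesssim\|\nabla u_0\|$. Dominated convergence proves the first assertion.

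For the second, compute $\mathbb E\|u_\varepsilon\|^2-\|\mathbb Eu_\varepsilon\|^2$ using (5) and the identity
$$\tfrac12+\tfrac12e^{-2\tau\gamma}\cos2\vartheta-e^{-2\tau\gamma}\cos^2\vartheta=\tfrac12(1-e^{-2\tau\gamma}).\qquad∎$$

**Proof of (c).** Fix $\xi\ne0$, and put $f=\Phi\xi$ and $\delta a=a^0-a$. Let $h$ solve $-\nabla\cdot a\nabla h=\nabla\cdot(\delta a\,f^0)$ with $\nabla h\in L^2(\mathbb R^d)$. Then $f^0-f-\nabla h$ is the gradient of a sublinear $a$-harmonic function. It vanishes by Caccioppoli's inequality and (2). Hence
$$\xi\cdot T_0\xi=\int f^0\cdot\delta a\,f=\int f^0\cdot\delta a\,f^0+\int\nabla h\cdot a\nabla h.$$
Exchanging $\omega_0$ and $\omega_0'$ reverses the signs of $\delta a$ and of $\xi\cdot T_0\xi$. We conclude:

$(*)$ *If $\delta a\ge0$ everywhere or $\delta a\le0$ everywhere, then $\xi\cdot T_0\xi$ has the same sign, and it vanishes only if $\delta a\,f=0$.*

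Suppose that $\gamma(\xi)=0$. The integrand defining $\gamma$ is continuous and nonnegative, so it vanishes at $\zeta=\xi$. Thus $\xi\cdot M\xi=0$ a.s., and $\mathbb E[\xi\cdot T_0\xi\mid\omega_0]=0$.

For the checkerboard, the exchange symmetry gives
$$\mathbb E[(\omega_0'-\omega_0)\,\xi\cdot T_0\xi]=-2\,\mathbb E[\omega_0\,\xi\cdot T_0\xi]=0.$$
By $(*)$, $(\omega_0'-\omega_0)f=0$ on $Q$ a.s. Given $\omega$, the event $\omega_0'\ne\omega_0$ has positive probability. So $f=0$ on $Q$ a.s., which contradicts $\mathbb E\int_Qf=\xi$.

For Poisson inclusions, $\omega_y$ is the configuration of points in $y+Q$, and the ball around any point of $Q$ covers $Q$. On the event $\{\omega_0=\emptyset\}$, $\delta a$ has the sign of $\alpha_1-\alpha_2$. So $\delta a\,f=0$ on this event, by $(*)$. Taking $\omega_0'\ne\emptyset$ gives $(a-\alpha_1)f=0$ on $Q$. This identity is trivial when $\omega_0\ne\emptyset$.

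By stationarity, $af=\alpha_1f$ everywhere. The sublinear function $\xi_\alpha\phi_\alpha$ is then harmonic, hence constant. So $f=\xi$ and $a\equiv\alpha_1\mathrm{Id}$, a contradiction. ∎

## 8. Proofs of the corollaries

**Corollary 3.** If $\varepsilon^dT_\varepsilon\to0$, apply Theorem 1. Otherwise $T_\varepsilon\ge\tau\varepsilon^{-d}$ along a sequence, for some $\tau>0$. At $t=\tau\varepsilon^{-d}$, Theorem 2(b) shows that every deterministic $w_\varepsilon$ satisfies
$$\mathbb E\|u_\varepsilon-w_\varepsilon\|^2\ge\mathbb E\|u_\varepsilon-\mathbb Eu_\varepsilon\|^2\to\frac12\int(1-e^{-2\tau\gamma})|\hat u_0|^2d^*\xi>0.\qquad∎$$

**Corollary 4.** Choose $f$ with $\hat f\in C_c^\infty(\mathbb R^d\setminus\{0\})$ and $\|f-u_0\|\le\|u_0\|/100$. Near $\operatorname{supp}\hat f$ we have $|p_\varepsilon|^{1/2}\to\sqrt q$ in $C^\infty$, and $|\nabla\sqrt q|\ge1$. By non-stationary phase, $f_t=\cos(t|p_\varepsilon(D)|^{1/2})f$ satisfies
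$$\|f_t\|_{L^2(|x|\le t/2)}=O(1/t),\qquad\|f_t\|^2=\tfrac12\|f\|^2+O(1/t),$$
uniformly for small $\varepsilon$. Hence $\|\bar u_\varepsilon(t)\|_{L^2(|x|\ge t/2)}\ge0.6\|u_0\|$ for $t\ge t_0$. By Theorem 1, the root-mean-square distance from $u_\varepsilon(t)$ to $\bar u_\varepsilon(t)$ is at most $0.1\|u_0\|$ when $\varepsilon$ is small and $t\le c\varepsilon^{-d}$. The triangle inequality concludes the proof. ∎
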